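\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The diffraction limit in nonlinear inverse scattering]{The diffraction limit in nonlinear inverse scattering: entropy bounds and logarithmic super-resolution}
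\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We address the question of whether multiple scattering can overcome the diffraction limit in imaging at one large wave number $\kappa$. For bounded measurable media in $\R^d$ with polynomially bounded resolvent, and at polynomially small noise, we show that the scattering amplitude carries at most $C\kappa^d(\log\kappa)^d$ bits, although it has about $\kappa^{2d-2}$ significant entries. Hence no such medium improves the resolution by more than a power of $\log \kappa$. Conversely, for $d\geq3$ we construct media in which the gain is a power of $\log\kappa$. In three dimensions and for contrasts of size $1/\log\kappa$ the optimal gain is $(\log\kappa)^{1/3+o(1)}$, while in two dimensions it is bounded. The upper bounds are obtained by running the comparison argument for covering numbers from \cite{DFRV26} on every cell of a mesoscopic grid.
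\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the resolution of the inverse medium problem at a fixed high frequency. We prove that multiple scattering can beat the diffraction limit in dimensions $d\geq3$, but only by a logarithmic factor.

Let $d\geq2$ and $\Omega=(-2,2)^d$. The model is the Helmholtz equation
\begin{equation}\label{eq:helm}
\Delta u_\omega+\kappa^2(1+m)u_\omega=0\ \text{ in }\R^d,\qquad u_\omega-e_\omega\ \text{ outgoing},\qquad e_\omega(x):=e^{i\kappa\omega\cdot x}.
\end{equation}
Here $\kappa$ is the wave number, $\omega\in S^{d-1}$ is the incident direction, and the unknown contrast $m\in L^\infty(\R^d;\C)$ vanishes outside $\Omega$. The data are given by the scattering amplitude
\[
\cA_m(\theta,\omega):=\int_\Omega e_{-\theta}\,m\,u_\omega\,dx,\qquad \theta,\omega\in S^{d-1},
\]
which is the far field pattern up to a factor $c_d\kappa^{(d+1)/2}$.

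The problem lies between two different counts. In the Born approximation, $\cA_m(\theta,\omega)$ is the Fourier transform of $m$ at $\kappa(\theta-\omega)$. Only frequencies up to $2\kappa$ appear, and about $\kappa^d$ features of $m$ are visible. This is the diffraction limit. As a matrix, however, $\cA_m$ has about $\kappa^{2d-2}$ significant entries, and its nonlinear part depends on all frequencies of $m$. In three dimensions, counting entries would therefore permit details of size $\kappa^{-4/3}$ instead of $\kappa^{-1}$. Whether multiple scattering leads to such a super-resolution has been debated in the imaging literature \cite{CC98,Sim06,SGC07}. The corresponding rigorous theory of increasing resolution \cite{KSZ24} treats the linearization at the homogeneous medium. Our aim is to answer the question for the nonlinear problem and for rough backgrounds.

\subsection{Main results}

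Let $G=(-\Delta-\kappa^2-i0)^{-1}$ be the outgoing resolvent and set
\[
Q(m):=\|(I-\kappa^2Gm)^{-1}\|_{L^2(\Omega)\to L^2(\Omega)},\qquad
\cM(\mu,Q):=\{m:\ \|m\|_\infty\leq\mu,\ Q(m)\leq Q\}.
\]
No regularity is imposed on $m$. The number $Q$ measures resonant amplification and will enter only through its logarithm. It is polynomial in $\kappa$ under very weak absorption (Lemma \ref{lem:Q}); see \cite{LSW21} for polynomial bounds at most frequencies in the absence of absorption.

We measure the data in the supremum norm and write $\cN(S,t)$ for the least number of sets of diameter at most $t$ which cover $S$. The information contained in the data at noise level $t$ is
\[
H(\mu,Q,t):=\log\cN\big(\{\cA_m:\ m\in\cM(\mu,Q)\},t\big).
\]
We fix $\mu_0\geq1$. Unless stated otherwise, constants depend only on $d$ and $\mu_0$.

\begin{thm}\label{thm:entropy}
Let $\kappa\geq16$, $0<\mu\leq\mu_0$, $Q\geq1$, $0<t\leq1$ and $L:=\log(\kappa Q/t)$. Then
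\begin{equation}\label{eq:entropy}
H(\mu,Q,t)\leq C\kappa^dL^{d-1}\Big((\log L)^{\frac d{d-1}}+\mu L\Big)+CL^{2d-1}.
\end{equation}
\end{thm}

Counting the entries of $\cA_m$ gives $C(\kappa+L)^{2d-2}L$ (Lemma \ref{lem:global}). When $Q$ and $1/t$ are polynomial in $\kappa$, the bound \eqref{eq:entropy} improves on this by a factor $\kappa^{d-2}$, up to logarithms.

To speak about resolution, let $D=[0,1]^d$. For $1/h\in\mathbb N$ let $X_h$ be the space of real functions which vanish outside $D$ and are constant on each of the $h^{-d}$ grid cubes of side $h$ in $D$.

\begin{defi}\label{def:res}
Let $A\geq3$. A \emph{host} $m_0\in\cM(\mu,\kappa^{A-3})$ \emph{resolves $h$ with exponent $A$} if
\begin{equation}\label{eq:res}
\|f_1-f_2\|_\infty\leq\kappa^A\|\cA_{m_0+f_1}-\cA_{m_0+f_2}\|_\infty\qquad\text{for all }f_1,f_2\in X_h\text{ with }\|f_i\|_\infty\leq\kappa^{-A}.
\end{equation}
The \emph{super-resolution factor} $\cR_\kappa(\mu,A)$ is the supremum of $1/(\kappa h)$ over all such $m_0$ and $h$.
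\end{defi}

For large $\kappa$ the amplitudes in \eqref{eq:res} are well defined by Lemma \ref{lem:Q}.

\begin{thm}\label{thm:res}
Let $A\geq A_0:=34d+50$. There are $c,C,\kappa_0>0$, depending on $d,\mu_0,A$, such that the following holds for $\kappa\geq\kappa_0$ and $\kappa^{-3}\leq\mu\leq\mu_0$.
\begin{enumerate}
\item In every dimension, the host $m_0=0$ resolves no $h<c/\kappa$.
\item If $d=2$, then $c\leq\cR_\kappa(\mu,A)\leq C$.
\item If $d\geq3$, then
\[
c\Big(\frac{\log\kappa}{\log\log\kappa}\Big)^{\frac1d}\leq\cR_\kappa(\mu,A)\leq C(\log\kappa)^{\frac{d-2}d}\Big((\log\log\kappa)^{\frac1{d-1}}+(\mu\log\kappa)^{\frac1d}\Big).
\]
\end{enumerate}
In particular, if $d=3$ and $\mu\leq1/\log\kappa$, then $\cR_\kappa(\mu,A)=(\log\kappa)^{1/3+o(1)}$.
\end{thm}

The standard convergence condition for the Born series is $\kappa\mu\ll1$, so contrasts of size $1/\log\kappa$ lie far inside the multiple scattering regime. A Lipschitz background of order one may also be added to them (Remark \ref{rmk:lip}). For $d=3$ and $\kappa^{-3}\leq\mu\leq1/\log\kappa$, the proof shows that \eqref{eq:entropy} is sharp as well:
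\begin{equation}\label{eq:sharp}
H(\mu,2,\kappa^{-A})=\kappa^3(\log\kappa)^{2+o(1)}\qquad\text{for }A>3A_0 .
\end{equation}

Theorem \ref{thm:entropy} also restricts the modulus of continuity around any host.

\begin{cor}\label{cor:mod}
Let $s>0$ and suppose that
\[
\cS:=\{m_0+f:\ f\text{ real},\ \supp f\subset D,\ \|f\|_{C^s}\leq1\}\subset\cM(\mu_0,Q).
\]
If $\varphi$ is non-decreasing and $\|m_1-m_2\|_\infty\leq\varphi(\|\cA_{m_1}-\cA_{m_2}\|_\infty)$ on $\cS$, then, with $\kappa,t,L$ as in Theorem \ref{thm:entropy} and $c=c(d,\mu_0,s)>0$,
\[
\varphi(t)\geq c\big(\kappa L+L^{2-1/d}\big)^{-s}.
\]
\end{cor}

We do not determine the exact power of $\log\kappa$ for $d\geq4$, nor for rough contrasts of order one. In the latter case and for $d=3$ it lies between $1/3$ and $2/3$. The exponent $A_0$ has not been optimized. Media with exponentially large $Q(m)$ are not covered by Theorem \ref{thm:res}.

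\subsection{Outline of the proof}

We start from the scheme which Dematt\`e, Felisi, R\"uland and Vel\'azquez \cite{DFRV26}, building on \cite{KRS21}, use for radiative transfer. A stability estimate forces the set of data to have covering numbers as large as those of the set of unknowns. The set of data is in turn controlled by a comparison operator, whose singular values are bounded through estimates for the equation and without explicit bases.

If this is done once for the whole scatterer, one only recovers the count $\kappa^{2d-2}$. We instead cover the medium by cells whose size is $\ell$ wavelengths, with $1\ll\ell\ll\kappa$, and use one comparison operator per cell. The singular vectors of these operators generate a \emph{sparse} matrix which determines the amplitude up to an exponentially small error.

\begin{thm}\label{thm:comp}
Let $1\leq\ell\leq\min\{\kappa,N\}$, $\mu\leq\mu_0$ and $Q\geq1$. There are integers
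\[
k\leq C\big(N^{d-1}+\ell^{d-1}\log(2\ell)+\mu\ell^d\big),\qquad n\leq C(\kappa/\ell)^dk^2,
\]
and a map $K\colon\cM(\mu,Q)\to\C^n$ such that $|K(m)|_\infty\leq C$ and
\begin{equation}\label{eq:comp}
\|\cA_{m_1}-\cA_{m_2}\|_\infty\leq C\kappa^4Q^2\big(k\,|K(m_1)-K(m_2)|_\infty+e^{-N}\big).
\end{equation}
\end{thm}

Optimizing over $\ell$ yields Theorem \ref{thm:entropy} and the upper bounds on the resolution. For the lower bounds we let the host be a superposition of weak gratings. Each grating shifts a block of high frequencies of the unknown into the visible ball. For $d\geq3$ each visible frequency is measured by a whole circle of pairs $(\theta,\omega)$, and this allows us to tell the blocks apart.

\begin{thm}\label{thm:host}
Let $\kappa$ be large. The host $m_0=0$ resolves every $h\geq C/\kappa$ with exponent $A_0$. If $d\geq3$, there is a real $m_0\in C_c^\infty(\Omega)$ with $\|m_0\|_\infty\leq\frac12\kappa^{-3}$ which resolves, with exponent $A_0$, every
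\[
h\geq\frac C\kappa\Big(\frac{\log\log\kappa}{\log\kappa}\Big)^{1/d}.
\]
\end{thm}

\subsection{Comparison with the literature}

The estimate of one feature per cubic wavelength is classical for weakly scattering volumes \cite{vH63}. Resolution beyond it was reported for nonlinear reconstructions in \cite{CC98} and attributed to multiple scattering in \cite{Sim06}, whereas the Cram\'er--Rao analysis in \cite{SGC07} found no systematic gain. Shifting frequencies by a grating is the principle of structured illumination \cite{Luk66,Gus00} and of grating-assisted tomography \cite{SCB06}, and we borrow it from there. In Theorem \ref{thm:host} all gratings are present simultaneously in a single static medium.

Increasing stability at high frequency was proved in \cite{Isa11,INUW14}; see \cite{LTS26} for recent work on low Fourier modes. The result closest to ours is due to Kow, Salo and Zou \cite{KSZ24}. They show that the far field map linearized at $m=0$ has about $\kappa^d$ stable singular values, followed by exponential decay. Part (1) of Theorem \ref{thm:res} is a simple version of this fact.

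For nonlinear problems, the entropy method goes back to Mandache \cite{Man01} and Di Cristo--Rondi \cite{DR03}. It was made frequency dependent in \cite{Isa13,KUW21} and extended to general geometries in \cite{KRS21,DFRV26}; see \cite{SJ26} for entropy in Calder\'on's problem. The frequency dependent bounds count the entries of the measurement operator. To our knowledge, neither an entropy bound of order $\kappa^{d+o(1)}$ in a dimension $d\geq3$ nor an unbounded super-resolution factor at polynomial noise had been proved before.

Our local spaces are those of the generalized finite element method of Babu\v ska and Lipton \cite{BL11}. Ma \cite{Ma23} proved the decay $\exp(-ck^{1/d})$ of the corresponding widths for a class of equations containing \eqref{eq:helm}. Hauck, Ma and Peterseim \cite{HMP26} recently obtained $\exp(-ck^{1/(d-1)})$ for $A$-harmonic functions. We need the latter exponent on cells which contain many wavelengths, with an explicit threshold, and we prove this in Proposition \ref{prop:local}. The proof adapts the trace and determinant argument of Li \cite{Li97}; see also \cite{CM98}.

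\subsection{Outline of the article}

Section \ref{sec:pre} collects facts about the direct problem. Theorem \ref{thm:comp} is proved in Section \ref{sec:comp} and Theorem \ref{thm:host} in Section \ref{sec:host}. In Section \ref{sec:cover} we compare covering numbers and deduce the main results.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and standard estimates}

We write $\mathsf C_r=(-r,r)^d$ and $\|u\|_U=\|u\|_{L^2(U)}$. If $\Pi$ is the Fourier multiplier given by the indicator function of $\Sigma\subset\R^d$ and $\chi$ is a multiplication operator, then Plancherel's theorem gives
\begin{equation}\label{eq:HS}
\|\Pi\chi\|_{\HS}^2=(2\pi)^{-d}|\Sigma|\,\|\chi\|_{L^2}^2 .
\end{equation}
A solution $u\in L^2(U)$ of $\Delta u+Vu=0$ with $|V|\leq C$ lies in $H^2_{\rm loc}(U)$. For Lipschitz $\zeta$ with compact support in $U$ it obeys Caccioppoli's inequality
\begin{equation}\label{eq:cacc}
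\int\zeta^2|\nabla u|^2\leq C\int(\zeta^2+|\nabla\zeta|^2)|u|^2 .
\end{equation}

\subsection{The direct problem}

We use the following classical facts \cite{Agm75,CK19}. The kernel of $G$ is symmetric. The operator $G\colon L^2(\Omega)\to L^2(\mathsf C_{10})$ is compact, with norm bounded uniformly in $\kappa\geq1$. Moreover, $\im\int(Gw)\bar w\geq0$ for $w\in L^2(\Omega)$, and $G(-\Delta-\kappa^2)w=w$ for $w\in C_c^\infty$. Problem \eqref{eq:helm} is equivalent to
\begin{equation}\label{eq:LS}
u_\omega=e_\omega+\kappa^2G(mu_\omega).
\end{equation}
Consequently,
\begin{equation}\label{eq:field}
\|u_\omega\|_{\mathsf C_{10}}\leq C\kappa^2Q\qquad\text{for }m\in\cM(\mu_0,Q).
\end{equation}

\begin{lem}\label{lem:Q}
\begin{enumerate}
\item If $f$ vanishes outside $\Omega$ and $\|f\|_\infty\leq c\kappa^{-2}/Q(m)$ with $c$ small, then $Q(m+f)\leq2Q(m)$.
\item If $\|m\|_\infty\leq\mu_0$ and $\im m\geq\alpha|m|$ for some $\alpha>0$, then $Q(m)\leq1+C\kappa^2/\alpha$.
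\end{enumerate}
\end{lem}

\begin{proof}
The first claim follows from a Neumann series. For the second, let $u-\kappa^2G(mu)=w$. We multiply by $\overline{mu}$, integrate and take imaginary parts to get $\int\im m\,|u|^2\leq\|w\|_\Omega\|mu\|_\Omega$. Since $|m|^2\leq\mu_0\im m/\alpha$, this gives $\|mu\|_\Omega\leq\mu_0\|w\|_\Omega/\alpha$, and so $\|u\|_\Omega\leq(1+C\kappa^2/\alpha)\|w\|_\Omega$. Invertibility follows from the Fredholm alternative.
\end{proof}

\subsection{Properties of the scattering amplitude}

\begin{lem}\label{lem:id}
Let $Q(m_1),Q(m_2)<\infty$ and let $u^1,u^2$ be the corresponding solutions of \eqref{eq:helm}. Then
\[
(\cA_{m_1}-\cA_{m_2})(\theta,\omega)=\int(m_1-m_2)\,u^1_\omega\,u^2_{-\theta}\,dx .
\]
\end{lem}

\begin{proof}
Insert \eqref{eq:LS} for $u^2_{-\theta}$ into $\int m_1u^1_\omega u^2_{-\theta}$, and \eqref{eq:LS} for $u^1_\omega$ into $\int m_2u^1_\omega u^2_{-\theta}$. By the symmetry of $G$, the difference of these integrals is $\cA_{m_1}(\theta,\omega)-\cA_{m_2}(-\omega,-\theta)$. The case $m_1=m_2$ shows that $\cA_{m_2}(-\omega,-\theta)=\cA_{m_2}(\theta,\omega)$.
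\end{proof}

\section{Local compression}\label{sec:comp}

In this section we prove Theorem \ref{thm:comp}. We work in the variable $\kappa x$, so that the equation reads $\Delta u+(1+m)u=0$ and $m$ vanishes outside $\mathsf C_{2\kappa}$.

\subsection{Formal discussion}

At accuracy $e^{-N}$, a cell of side $\ell$ should communicate with its surroundings through about $(\ell+N)^{d-1}$ modes. Describing all cells then takes $(\kappa/\ell)^d(\ell+N)^{2d-2}$ numbers. This is smallest for $\ell\approx N$, where it equals $\kappa^dN^{d-2}$.

Two points require care. First, a rough medium may support further states in the bulk of a cell, which accounts for the term $\mu\ell^d$ in Theorem \ref{thm:comp}. Second, the cells overlap, and two media with nearly the same data need not have nearby fields. We will therefore never compare the fields themselves, but only transfer their coefficients from one medium to the other.

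\subsection{Singular values on a single cell}

Let $\ell\geq1$, and let $V\in L^\infty(\mathsf C_{3\ell})$ satisfy $|V-z|\leq\mu$ for some constant $z$ with $|z|\leq1+\mu_0$. The case needed below is $z=1$. Let $\cH$ be the closed subspace of $L^2(\mathsf C_{3\ell})$ formed by the solutions of $\Delta u+Vu=0$. Our comparison operator is the restriction $T\colon\cH\to L^2(\mathsf C_{2\ell})$, which is compact by \eqref{eq:cacc}. We first remove one thin layer.

\begin{lem}\label{lem:step}
Let $0<\eta\leq1$ and $2\ell\leq r\leq3\ell$. There is an operator $B$ on $L^2(\mathsf C_r)$, with values in a Hilbert space, such that
\begin{gather*}
\|u\|_{\mathsf C_{r-\eta}}^2\leq\|Bu\|^2+\tfrac14\|u\|_{\mathsf C_r}^2\qquad\text{for all }u\in\cH,\\
\|B\|_{\HS}^2\leq C\ell^{d-1}\big(\eta^{1-d}+\log(2\ell)+\mu\ell\big).
\end{gather*}
\end{lem}

\begin{proof}
Let $\delta(x)=r-|x|_\infty$, and let $s_j=2^j\eta$ for those $j\geq0$ with $s_j\leq r$. Mollifying an indicator function at scale $s_j/4$, we find $0\leq\chi_j\leq1$ with
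\[
\chi_j=1\text{ on }\{s_j\leq\delta\leq2s_j\},\qquad\supp\chi_j\subset\{s_j/2\leq\delta\leq5s_j/2\},\qquad|\nabla^i\chi_j|\leq Cs_j^{-i}\quad(i=1,2).
\]
Thus $\sum_j\chi_j^2\geq1$ on $\mathsf C_{r-\eta}$. The sets $Z_j=\{s_j/4<\delta<3s_j\}\subset\mathsf C_r$ have overlap at most four, and $|Z_j|\leq C\ell^{d-1}s_j$.

By \eqref{eq:cacc}, $\|\nabla u\|_{\supp\chi_j}\leq C(1+s_j^{-1})\|u\|_{Z_j}$. Since
\[
(\Delta+z)(\chi_ju)=(z-V)\chi_ju+2\nabla\chi_j\cdot\nabla u+(\Delta\chi_j)u,
\]
it follows that
\[
\|(\Delta+z)(\chi_ju)\|_{\R^d}\leq Cb_j\|u\|_{Z_j},\qquad b_j:=\mu+s_j^{-1}+s_j^{-2}.
\]
Let $\Pi_j$ be the Fourier projection onto $\Sigma_j=\{\xi:||\xi|^2-z|\leq\lambda b_j\}$. Then $\|(1-\Pi_j)\chi_ju\|\leq C\lambda^{-1}\|u\|_{Z_j}$. If we fix the constant $\lambda$ large enough, the first claim holds with $Bu:=(\Pi_j\chi_ju)_j$.

In polar coordinates, $|\Sigma_j|\leq C(b_j+b_j^{d/2})$. This is at most $Cs_j^{-d}$ if $s_j\leq1$, and at most $C(\mu+s_j^{-1})$ if $s_j>1$. By \eqref{eq:HS},
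\[
\|B\|_{\HS}^2\leq C\ell^{d-1}\Big(\sum_{s_j\leq1}s_j^{1-d}+\sum_{1<s_j\leq3\ell}(1+\mu s_j)\Big),
\]
which gives the second claim.
\end{proof}

The lemma is iterated by means of determinants, so that the number of modes does not add up over the steps.

\begin{prop}\label{prop:local}
Let $N\geq\ell$ and $k:=\lceil C_1(N^{d-1}+\ell^{d-1}\log(2\ell)+\mu\ell^d)\rceil$ with $C_1$ large. There are $\psi_1,\dots,\psi_k\in\cH$, of which the nonzero ones are orthonormal, such that
\begin{equation}\label{eq:approx}
\Big\|u-\sum_{a=1}^k(u,\psi_a)\psi_a\Big\|_{H^1(\mathsf C_\ell)}\leq Ce^{-N}\|u\|_{\mathsf C_{3\ell}}\qquad\text{for all }u\in\cH .
\end{equation}
\end{prop}

\begin{proof}
We claim that fewer than $k$ singular values of $T$ exceed $e^{-N}$. Otherwise there is a $k$-dimensional space $Y\subset\cH$ on which $\|Tu\|>e^{-N}\|u\|$ for $u\neq0$. Put $\nu=\lceil3N\rceil$ and $\eta=\ell/\nu$. The forms $q_i(u)=\|u\|^2_{\mathsf C_{3\ell-i\eta}}$, $0\leq i\leq\nu$, are then positive definite on $Y$.

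For large $C_1$, the operators of Lemma \ref{lem:step} satisfy $\|B\|_{\HS}^2\leq k/4$. Choose a basis $u_1,\dots,u_k$ of $Y$ which is orthonormal for $q_i$ and orthogonal for $q_{i+1}$. The lemma gives $\sum_aq_{i+1}(u_a)\leq\|B\|_{\HS}^2+k/4\leq k/2$. By the inequality of arithmetic and geometric means,
\[
\frac{\det q_{i+1}}{\det q_i}=\prod_{a=1}^kq_{i+1}(u_a)\leq2^{-k}.
\]
Hence $\det q_\nu/\det q_0\leq2^{-k\nu}\leq e^{-2Nk}$. This contradicts $q_\nu>e^{-2N}q_0$ on $Y\setminus\{0\}$, and the claim follows.

Let the $\psi_a$ be the singular vectors with singular value larger than $e^{-N}$, completed by zeros. The function on the left of \eqref{eq:approx} belongs to $\cH$ and has norm at most $e^{-N}\|u\|_{\mathsf C_{3\ell}}$ in $L^2(\mathsf C_{2\ell})$. It remains to apply \eqref{eq:cacc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}

We argue in three steps.

\emph{Step 1: The matrix.}
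Fix $\phi\in C_c^\infty(\mathsf C_1)$ such that $\phi_j(x)=\phi(x/\ell-j)$, $j\in\Z^d$, is a partition of unity. Let
\[
J=\{j\in\Z^d:\ \ell|j|_\infty\leq2\kappa+5\ell\},\qquad\Phi=\sum_{j\in J}\phi_j .
\]
Then $\#J\leq C(\kappa/\ell)^d$ and $\Phi=1$ on $\mathsf C_{2\kappa+4\ell}$. The cubes $\ell j+\mathsf C_{3\ell}$, $j\in J$, lie in $\mathsf C_{10\kappa}$ and have bounded overlap.

For each $m\in\cM(\mu,Q)$ and $j\in J$, choose functions $\psi^m_{j,1},\dots,\psi^m_{j,k}$ by applying Proposition \ref{prop:local} on $\ell j+\mathsf C_{3\ell}$ with $V=1+m$. If $\ell|j|_\infty\geq2\kappa+3\ell$, then $V=1$ on this cube, and we make \emph{the same choice for all} $m$. Define the bilinear form and the matrix
\[
b_m(v,w)=\int\nabla v\cdot\nabla w-(1+m)vw,\qquad K(m)_{(j,a),(j',a')}=b_m\big(\phi_j\psi^m_{j,a},\phi_{j'}\psi^m_{j',a'}\big).
\]
By \eqref{eq:cacc} all entries are bounded by $C$. They vanish unless $|j-j'|_\infty\leq1$. We may thus regard $K(m)$ as a vector in $\C^n$ with $n\leq3^dk^2\,\#J$. The operator norm of a matrix with this pattern is at most $3^dk$ times its largest entry.

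\emph{Step 2: Transferring coefficients.}
Let $m_1,m_2\in\cM(\mu,Q)$, and abbreviate $b_i=b_{m_i}$ and $\psi^i=\psi^{m_i}$. Fix $\theta,\omega$, and let $u$ and $v$ be the rescaled fields $u^1_\omega$ and $u^2_{-\theta}$. By \eqref{eq:field}, their norms in $L^2(\mathsf C_{10\kappa})$ are at most $E:=C\kappa^{d/2+2}Q$. With scalar products taken in $L^2(\ell j+\mathsf C_{3\ell})$, set
\[
\alpha_{j,a}=(u,\psi^1_{j,a}),\qquad\beta_{j,a}=(v,\psi^2_{j,a}).
\]
Bessel's inequality gives $|\alpha|_2+|\beta|_2\leq CE$. For $i=1,2$ define
\[
U_i=\sum_{j,a}\alpha_{j,a}\phi_j\psi^i_{j,a},\qquad V_i=\sum_{j,a}\beta_{j,a}\phi_j\psi^i_{j,a}.
\]
For fixed $j$, the sum $\sum_a\alpha_{j,a}\psi^i_{j,a}$ is a solution on $\ell j+\mathsf C_{3\ell}$ whose $L^2$ norm is at most $(\sum_a|\alpha_{j,a}|^2)^{1/2}$, and likewise for $\beta$. So \eqref{eq:cacc}, \eqref{eq:approx} and the bounded overlap yield
\begin{equation}\label{eq:UV}
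\|U_i\|_{H^1}+\|V_i\|_{H^1}\leq CE,\qquad\|U_1-\Phi u\|_{H^1}+\|V_2-\Phi v\|_{H^1}\leq Ce^{-N}E .
\end{equation}
The differences $U_1-U_2$ and $V_1-V_2$ need not be small. By our choice of the outer bases, however, they have compact support in $\mathsf C_{2\kappa+4\ell}$, where $\Phi=1$. The equations for $u$ and $v$ therefore give
\begin{equation}\label{eq:orth}
b_1(\Phi u,V_1-V_2)=0,\qquad b_2(U_1-U_2,\Phi v)=0 .
\end{equation}

\emph{Step 3: Conclusion.}
Write $\approx$ for equality up to an error bounded by $Ce^{-N}E^2$. From \eqref{eq:UV} and \eqref{eq:orth} we obtain
\begin{align*}
\alpha^TK(m_1)\beta&=b_1(U_1,V_1)\approx b_1(\Phi u,V_1)=b_1(\Phi u,V_2)\approx b_1(\Phi u,\Phi v),\\
\alpha^TK(m_2)\beta&=b_2(U_2,V_2)\approx b_2(U_2,\Phi v)=b_2(U_1,\Phi v)\approx b_2(\Phi u,\Phi v).
\end{align*}
By Lemma \ref{lem:id} and the change of variables,
\[
\kappa^d(\cA_{m_1}-\cA_{m_2})(\theta,\omega)=\int(m_1-m_2)uv=(b_2-b_1)(\Phi u,\Phi v)\approx\alpha^T\big(K(m_2)-K(m_1)\big)\beta .
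\]
Since $\kappa^{-d}E^2\leq C\kappa^4Q^2$, this proves \eqref{eq:comp}. \qed

\section{Construction of a super-resolving host}\label{sec:host}

In this section we prove Theorem \ref{thm:host}. We return to the original variables and assume that $\kappa$ is large. Set
\[
\tau:=\kappa^{-17d-25},\qquad\text{so that }\tau^2=\kappa^{-A_0}.
\]
For $d\geq3$ let $P=c_0(\log\kappa/\log\log\kappa)^{1/d}$, with a small constant $c_0$ to be fixed below. Tile $\R^d$ by closed cubes of diameter $1/20$, and let $I_1,\dots,I_M$ be those which meet $\{5/2\leq|g|\leq P+2\}$. Then $cP^d\leq M\leq CP^d\leq\kappa$. We will choose points $g_i\in I_i$, and we denote by $\Gamma$ the family of the $2M$ vectors $\pm g_i$. Fix $\chi\in C_c^\infty(\Omega;[0,1])$ with $\chi=1$ near $D$, and define the real function
\[
m_0(x)=\tau\chi(x)\sum_{\gamma\in\Gamma}e^{i\kappa\gamma\cdot x}.
\]
For the claim about the zero host we take instead $\Gamma=\emptyset$ and $P=3/2$, with any $d\geq2$. In both cases $\|m_0\|_\infty\leq2\kappa\tau\leq\frac12\kappa^{-3}$. Since $|\gamma|\geq2.45$,
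\begin{equation}\label{eq:nonres}
|\omega+\gamma|^2-1\geq1\qquad\text{for }\omega\in S^{d-1},\ \gamma\in\Gamma .
\end{equation}

\subsection{The second order expansion}

Let $f_1,f_2$ vanish outside $D$ and satisfy $\|f_i\|_\infty\leq\tau^2$. Put
\[
f=f_1-f_2,\qquad F(\xi)=\int f(x)e^{i\kappa\xi\cdot x}\,dx,\qquad\varepsilon=\|\cA_{m_0+f_1}-\cA_{m_0+f_2}\|_\infty .
\]
We call $(q,p)\in\R^d\times\R^d$ \emph{admissible} if $p\perp q$ and $|p|^2+|q|^2/4=1$. Then $\omega=p+q/2$ and $\theta=p-q/2$ are unit vectors. With $a_\gamma:=|\gamma|^2+\gamma\cdot q$ we have
\begin{equation}\label{eq:den}
|\omega+\gamma|^2-1=a_\gamma+2\gamma\cdot p,\qquad|\gamma-\theta|^2-1=a_\gamma-2\gamma\cdot p .
\end{equation}
Define
\begin{equation}\label{eq:S}
S(q,p):=F(q)+\tau\sum_{\gamma\in\Gamma}\frac{2a_\gamma}{a_\gamma^2-4(\gamma\cdot p)^2}\,F(q+\gamma).
\end{equation}

\begin{lem}\label{lem:born}
For all admissible $(q,p)$ we have $|S(q,p)|\leq\varepsilon+C\kappa^6\tau^2\|f\|_\infty$.
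\end{lem}

\begin{proof}
Let $\zeta=\omega+\gamma$ and consider the operator
\[
\mathcal L=\frac{2i\kappa\zeta\cdot\nabla+\Delta}{\kappa^2(|\zeta|^2-1)} .
\]
By \eqref{eq:nonres} its coefficients are $O(\kappa^{-1})$. Put $\nu=17d+25$ and $w=\sum_{j=0}^{\nu-1}\mathcal L^j\chi$. Then
\[
(-\Delta-\kappa^2)(e^{i\kappa\zeta\cdot x}w)=\kappa^2(|\zeta|^2-1)e^{i\kappa\zeta\cdot x}(\chi-\mathcal L^\nu\chi),
\]
where $w=1$ on $D$ and $\|\mathcal L^\nu\chi\|_\infty\leq C\tau$. Applying $G$, we get
\[
\kappa^2G(\chi e^{i\kappa\zeta\cdot x})=\frac{e^{i\kappa\zeta\cdot x}}{|\zeta|^2-1}+O(\kappa^2\tau)\qquad\text{in }L^2(D).
\]

For $m=m_0+f_i$ we have $\|\kappa^2Gm\|\leq C\kappa^3\tau$. The Neumann series for \eqref{eq:LS} thus gives $u^i_\omega=e_\omega+\kappa^2G(m_0e_\omega)+O(\kappa^6\tau^2)$ in $L^2(\Omega)$. Hence
\[
u^i_\omega=e_\omega\Big(1+\tau\sum_{\gamma\in\Gamma}\frac{e^{i\kappa\gamma\cdot x}}{|\omega+\gamma|^2-1}\Big)+O(\kappa^6\tau^2)\qquad\text{in }L^2(D).
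\]
We insert this expansion for $u^1_\omega$ and $u^2_{-\theta}$ into Lemma \ref{lem:id}. By \eqref{eq:den}, the terms of order $0$ and $1$ in $\tau$ add up to $S(q,p)$. All other terms are $O(\kappa^6\tau^2\|f\|_\infty)$.
\end{proof}

\subsection{Separation of the gratings}

As functions of $p$, the terms in \eqref{eq:S} have different complex poles. We isolate one term by passing to its pole. A random choice of the $g_i$ keeps the other poles at a distance.

\begin{lem}\label{lem:poles}
Let $d\geq3$ and let $c_0$ be small. There are points $g_i\in I_i$ and a set $\cB\subset\R^d$ with $|\cB|\leq\kappa^{-d-1}$, both independent of $f$, such that
\[
\tau|F(\xi)|\leq\kappa^{16d+17}\sup_{(q,p)\text{ admissible}}|S(q,p)|\qquad\text{whenever }\tfrac32\leq|\xi|\leq P,\ \xi\notin\cB .
\]
\end{lem}

\begin{proof}
\emph{Step 1: Geometry.}
Let $3/2\leq|\xi|\leq P$. If $q_*$ has length $3/2$ and forms the angle $2\pi/3$ with $\xi$, then $5/2\leq|\xi-q_*|\leq P+2$. Let $i=i(\xi)$ be the least index for which $I_i$ contains a point $\xi-q_*$ of this form. This is a Borel function of $\xi$. Put $g=g_i$ and $q=\xi-g$, so that $|q-q_*|\leq1/20$.

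Let $g_\perp$ be the component of $g$ orthogonal to $q$. It is also the component of $\xi$ orthogonal to $q$. The angle between $q$ and $\xi$ differs from $2\pi/3$ by less than $1/25$, and therefore
\begin{equation}\label{eq:geom}
|g_\perp|\geq1,\qquad g\cdot q=\xi\cdot q-|q|^2\leq-1,\qquad\rho:=\sqrt{1-|q|^2/4}\geq\tfrac12 .
\end{equation}
Let $\mathbf e_1=g_\perp/|g_\perp|$. As $d\geq3$, there is a unit vector $\mathbf e_2$ orthogonal to $q$ and $\mathbf e_1$. For real $\sigma$, the vector $p(\sigma)=\rho(\cos\sigma\,\mathbf e_1+\sin\sigma\,\mathbf e_2)$ forms an admissible pair with $q$.

By \eqref{eq:nonres} and \eqref{eq:den}, $a_g\geq1+2\rho|g_\perp|$. Hence there is $y>0$ with $2\rho|g_\perp|\cosh y=a_g$, and \eqref{eq:geom} gives $e^y\leq CP^2$. The complex vector $p_0=p(iy)$ satisfies
\[
2g\cdot p_0=a_g,\qquad\re p_0=\frac{a_g\,g_\perp}{2|g_\perp|^2}.
\]

\emph{Step 2: Evaluation at the pole.}
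Set
\[
E_\gamma(\sigma)=a_\gamma^2-4(\gamma\cdot p(\sigma))^2,\qquad\Theta(\sigma)=S(q,p(\sigma))\prod_{\gamma\in\Gamma}E_\gamma(\sigma).
\]
Then $\Theta$ is a trigonometric polynomial of degree at most $4M$, and $|E_\gamma|\leq CP^4$ on the real line. By the maximum principle,
\[
|\Theta(iy)|\leq e^{4My}\max_{\R}|\Theta|\leq(CP)^{16M}\sup|S| .
\]
On the other hand $E_g(iy)=0$, so that
\[
\Theta(iy)=2\tau a_gF(\xi)\,E_{-g}(iy)\prod_{j\neq i}E_{g_j}(iy)E_{-g_j}(iy).
\]
Here $a_g\geq1$, and $|E_{-g}(iy)|=|a_{-g}^2-a_g^2|=4|g|^2|g\cdot q|\geq1$ by \eqref{eq:geom}. Each remaining $E_{\pm g_j}(iy)$ is a product of two factors $a_\gamma\pm2\gamma\cdot p_0$, which we bound from below by the moduli of their real parts. This yields
\begin{equation}\label{eq:W}
\tau|F(\xi)|\,W(\xi)\leq(CP)^{16M}\sup|S|,\qquad
W(\xi):=\prod_{j\neq i}\ \prod_{s,s'=\pm1}\big||g_j|^2+g_j\cdot(sq+2s'\re p_0)\big| .
\end{equation}

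\emph{Step 3: Choice of the gratings.}
Let the $g_j$ be independent and uniformly distributed in $I_j$. Fix $\xi$ and condition on $g_{i(\xi)}$. This fixes $q$ and $\re p_0$. Each factor $X$ of $W(\xi)$ is then the modulus of a monic quadratic polynomial in the first coordinate of $g_j$. Therefore $\mathbb P(X\leq\lambda)\leq C\lambda^{1/2}$ for all $\lambda>0$, and $\mathbb EX^{-1/4}\leq C$.

By H\"older's inequality for the four factors with the same $j$, and by independence for different $j$, we get $\mathbb E\,W(\xi)^{-1/16}\leq C^M$. By Fubini's theorem there is a realization with
\[
\int_{3/2\leq|\xi|\leq P}W(\xi)^{-1/16}\,d\xi\leq C_2^M .
\]
Let $\cB$ be the set where the integrand exceeds $C_2^M\kappa^{d+1}$, so that $|\cB|\leq\kappa^{-d-1}$. Outside $\cB$, \eqref{eq:W} gives $\tau|F(\xi)|\leq(CP)^{16M}\kappa^{16d+16}\sup|S|$. Since $M\leq CP^d$, we have $(CP)^{16M}\leq\kappa$ if $c_0$ is small.
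\end{proof}

\subsection{Proof of Theorem \ref{thm:host}}

Choose the $g_i$ and $\cB$ as in Lemma \ref{lem:poles}. For the zero host let $\cB=\emptyset$. If $|\xi|\leq3/2$, we take $q=\xi$ in \eqref{eq:S}. By \eqref{eq:nonres} and \eqref{eq:den}, this gives $|F(\xi)|\leq\sup|S|+4M\tau\|f\|_\infty$. Together with Lemmas \ref{lem:born} and \ref{lem:poles}, we obtain
\begin{equation}\label{eq:Fsup}
F_*:=\sup_{|\xi|\leq P,\ \xi\notin\cB}|F(\xi)|\leq\kappa^{16d+17}\big(\tau^{-1}\varepsilon+C\kappa^6\tau\|f\|_\infty\big).
\end{equation}

Now let $f\in X_h$ with $P\kappa h\geq16d^{3/2}$. For a translation by $y\in(0,h]$ along a coordinate axis $\mathbf e$, we have $\|f(\cdot+y\mathbf e)-f\|_{L^2}^2\leq4(y/h)\|f\|_{L^2}^2$. We write the left side on the Fourier side and average over $0<y<2/\lambda$, where $\lambda=P\kappa/\sqrt d$. This shows that the frequencies whose component along $\mathbf e$ has modulus at least $\lambda$ carry at most the fraction $4/(\lambda h)\leq1/(4d)$ of $\|f\|_{L^2}^2$.

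Hence, in the identity
\[
\|f\|_{L^2}^2=\Big(\frac\kappa{2\pi}\Big)^d\int|F(\xi)|^2\,d\xi,
\]
the region $|\xi|>P$ contributes at most $\frac14\|f\|_{L^2}^2$. Since $|F|\leq\|f\|_{L^2}$, the set $\cB$ contributes at most $\kappa^{-1}\|f\|_{L^2}^2$. It follows that $\|f\|_{L^2}\leq C(P\kappa)^{d/2}F_*$, and so
\[
\|f\|_\infty\leq h^{-d/2}\|f\|_{L^2}\leq C(P\kappa)^dF_*\leq\kappa^{d+1}F_* .
\]
We insert \eqref{eq:Fsup}. The coefficient of $\|f\|_\infty$ on the right becomes $C\kappa^{17d+24}\tau=C/\kappa$, so this term can be absorbed. We conclude that $\|f\|_\infty\leq\tau^{-2}\varepsilon$, which is \eqref{eq:res} with $A=A_0$. Finally, $Q(m_0)\leq2$ by Lemma \ref{lem:Q}. \qed

\section{Covering numbers and proofs of the main results}\label{sec:cover}

We use two elementary facts about covering numbers \cite{KT59}. A subset of $S$ whose points have mutual distances larger than $t$ has at most $\cN(S,t)$ elements. By volume comparison, a ball $S$ of radius $r$ in a normed space of real dimension $n$ satisfies
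\begin{equation}\label{eq:vol}
\log\cN(S,t)\leq n\log(1+4r/t).
\end{equation}

\subsection{The global count}

For $d=2$ we will use the following bound in the spirit of \cite{Man01,Isa13}.

\begin{lem}\label{lem:global}
In the setting of Theorem \ref{thm:entropy}, $H(\mu,Q,t)\leq C(\kappa+L)^{2d-2}L$.
\end{lem}

\begin{proof}
We have $\cA_m(\theta,\omega)=\int e_{-\theta}T_me_\omega$, where $T_m=m(I-\kappa^2Gm)^{-1}$ has norm at most $\mu_0Q$. For an integer $\nu\geq C\kappa$, the Taylor polynomial of $e^{i\kappa\omega\cdot x}$ of degree $\nu-1$ has error at most $(C\kappa/\nu)^\nu\leq e^{-\nu}$ on $\Omega$. The restrictions to $S^{d-1}$ of polynomials of degree less than $\nu$ form a space of dimension at most $C\nu^{d-1}$. Hence all $\cA_m$ lie within $CQe^{-\nu}$ of a ball of radius $CQ$ in a fixed space of dimension at most $C\nu^{2d-2}$. We take $\nu=\lceil C(\kappa+L)\rceil$ and apply \eqref{eq:vol}.
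\end{proof}

\subsection{The comparison argument and proof of Theorem \ref{thm:entropy}}

Let $N=C_0L$, where $C_0$ is so large that $N\geq\max\{e,\mu_0\}$ and that $C\kappa^4Q^2e^{-N}\leq t/2$ for the constant $C$ in \eqref{eq:comp}. Choose
\[
\ell=\min\Big\{\kappa,\ \frac N{(\log N)^{1/(d-1)}},\ \Big(\frac{N^{d-1}}\mu\Big)^{1/d}\Big\}.
\]
Then $1\leq\ell\leq\min\{\kappa,N\}$, and Theorem \ref{thm:comp} applies with $k\leq CN^{d-1}$.

Cover $K(\cM(\mu,Q))$ by sets of diameter at most $e^{-N}/k$. By \eqref{eq:comp}, two media which $K$ maps into the same set have amplitudes at distance at most $t$. By \eqref{eq:vol},
\[
H(\mu,Q,t)\leq2n\log(1+Cke^N)\leq C(\kappa/\ell)^dN^{2d-1}.
\]
Since
\[
(\kappa/\ell)^d\leq1+\kappa^dN^{-d}(\log N)^{\frac d{d-1}}+\mu\kappa^dN^{1-d},
\]
this proves \eqref{eq:entropy}. \qed

\subsection{Proofs of Theorem \ref{thm:res} and Corollary \ref{cor:mod}}

\begin{proof}[Proof of Theorem \ref{thm:res}]
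The lower bounds in (2) and (3) follow from Theorem \ref{thm:host}, because \eqref{eq:res} becomes weaker as $A$ increases.

For the upper bounds, suppose that $m_0\in\cM(\mu,\kappa^{A-3})$ resolves $h$. Consider all $f\in X_h$ with values in $\kappa^{-2A}\Z\cap[0,\kappa^{-A}]$. There are at least $\kappa^{Ah^{-d}}$ of them. By Lemma \ref{lem:Q}, the media $m_0+f$ belong to $\cM(2\mu,\kappa^A)$. By \eqref{eq:res}, their amplitudes have mutual distances at least $\kappa^{-3A}$. Therefore
\begin{equation}\label{eq:pack}
Ah^{-d}\log\kappa\leq H\big(2\mu,\kappa^A,\tfrac12\kappa^{-3A}\big).
\end{equation}
Here $L$ is comparable to $\log\kappa$. For $d=2$, Lemma \ref{lem:global} gives $h^{-2}\leq C\kappa^2$. For $d\geq3$, Theorem \ref{thm:entropy}, applied with $2\mu_0$ in place of $\mu_0$, gives
\[
(\kappa h)^{-d}\leq C(\log\kappa)^{d-2}\big((\log\log\kappa)^{\frac d{d-1}}+\mu\log\kappa\big).
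\]
This proves (2) and (3).

For (1), let $\nu=\lceil C\kappa\rceil$ with $C$ large, and suppose that $h^{-d}>\nu^d$. Then some nonzero $f\in X_h$ is orthogonal to all polynomials of degree less than $\nu$. By Taylor's formula,
\[
\Big|\int fe^{i\kappa q\cdot x}\,dx\Big|\leq e^{-\nu}\|f\|_\infty\qquad\text{for }|q|\leq2 .
\]
Thus $\|\cA_{sf}-\cA_0\|_\infty\leq se^{-\nu}\|f\|_\infty+O(s^2)$ as $s\downarrow0$. This contradicts \eqref{eq:res} once $\kappa^Ae^{-\nu}<1$.
\end{proof}

For the host of Theorem \ref{thm:host} and $A=A_0$, the media used in \eqref{eq:pack} even lie in $\cM(\kappa^{-3},2)$. For $d=3$ this gives $H(\kappa^{-3},2,\frac12\kappa^{-3A_0})\geq c\kappa^3(\log\kappa)^2/\log\log\kappa$, which together with \eqref{eq:entropy} proves \eqref{eq:sharp}.

\begin{proof}[Proof of Corollary \ref{cor:mod}]
In each grid cube of side $h$ in $D$, either place or omit a fixed smooth bump rescaled to height $ch^s$. For small $c$ this produces $2^{h^{-d}}$ elements of $\cS$ with mutual distances $ch^s$. By Theorem \ref{thm:entropy}, $H(\mu_0,Q,t)\leq C(\kappa L+L^{2-1/d})^d$. We may therefore choose $1/h\leq C(\kappa L+L^{2-1/d})$ such that $h^{-d}\log2>H(\mu_0,Q,t)$. Then two of these elements have amplitudes at distance at most $t$, and so $\varphi(t)\geq ch^s$.
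\end{proof}

By Lemma \ref{lem:Q}, the hypothesis of the corollary holds with $Q=C\kappa^2/\alpha$ if, for some $0<\alpha\leq1$, we have $\|m_0\|_\infty\leq\mu_0-1$, $\im m_0\geq\alpha|m_0|$, and $\im m_0\geq\alpha$ on $D$.

\begin{rmk}\label{rmk:lip}
Proposition \ref{prop:local} uses $\mu$ only as a bound for $|V-z|$, with a constant $z$ that may depend on the cell. Suppose that $m=m'+m''$ is bounded by $\mu_0$, where $m'$ is bounded and Lipschitz uniformly in $\kappa$ and $\|m''\|_\infty\leq\mu$. Then on each cell $|V-z|\leq\mu+C\ell/\kappa$ for a suitable $z$. When $L\leq C\log\kappa$, the additional term is smaller than $1/L$ for large $\kappa$. In this regime \eqref{eq:entropy} and the upper bounds of Theorem \ref{thm:res} therefore hold for all such media, with $\mu$ measuring only the rough part and with constants depending also on the bounds for $m'$.
\end{rmk}

\end{document}
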